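\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremnn}{Theorem}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\tp}{\operatorname{end}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\kos}{/\!\!/}

\begin{document}

\title{Degree bounds for the cohomology of finite group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We make the finite generation theorem of Friedlander and Suslin effective. The largest degree needed to generate the cohomology ring of a finite group scheme of order at most $p^n$ turns out to be doubly exponential in $n$, and so does the largest regularity. In particular, Symonds' degree bounds and Benson's regularity conjecture, which hold for finite groups, fail for finite group schemes in every positive characteristic, already for restricted Lie algebras.
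\end{abstract}

\maketitle

\section{Introduction}

Let $\kk$ be a field of characteristic $p>0$. Friedlander and Suslin \cite{FS} proved that the cohomology ring $H^*(G,\kk)$ of a finite group scheme $G$ is finitely generated, by constructing universal classes in the cohomology of the general linear group. Touz\'e obtained a larger family of universal classes, first by explicit cocycles \cite{TouzeUniv} and then from the collapse of the twisting spectral sequence \cite{TouzeTwist}. Both families were built for the sake of the following statement.

\begin{theoremnn}[\cite{FS,VdK,TVdK}]
Let $G$ be a finite or a reductive group scheme over $\kk$, acting on a finitely generated commutative $\kk$-algebra $A$. Then the algebra $H^*(G,A)$ is finitely generated.
\end{theoremnn}

The proofs end with an appeal to noetherianity, and they do not tell in which degrees the generators lie. The same goes for the extensions to a noetherian base in \cite{VdKBase,Lau}. For an ordinary finite group $G\ne 1$, this question was answered by Symonds. He proved in \cite{Sym1} Benson's conjecture \cite{Benson} that $H^*(G,\kk)$ has Castelnuovo--Mumford regularity zero, and he deduced that this ring is generated in degrees at most $|G|-1$. He also proved in \cite{Sym2} that the invariant ring $S(V)^G$ of a representation of dimension $v\ge2$ is generated in degrees at most $v(|G|-1)$. As far as we know, no explicit bound was available for arbitrary finite group schemes.

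In this article we determine what replaces these bounds for finite group schemes. The \emph{order} of $G$ is the dimension of its coordinate algebra. We let $\beta(G)$ be the least integer such that $H^*(G,\kk)$ is generated in degrees at most $\beta(G)$. We let $\Reg(G)$ be the regularity of this ring, whose definition is recalled in section \ref{subsec-reg}.

\begin{theorem}\label{thm-main}
Let $\beta_n$ and $\Reg_n$ be the suprema of $\beta(G)$ and of $\Reg(G)$ over the finite group schemes over $\kk$ of order at most $p^n$. There is an absolute constant $c>0$ such that
$$2^{2^{cn}}\;\le\;\beta_n,\ \Reg_n\;\le\; p^{\,2n(n+3)^2\,2^n}\;.$$
The upper bounds hold for all $n\ge1$, and the lower bounds hold as soon as $n$ is large enough with respect to $p$.
\end{theorem}

Thus, for a fixed $p$, the degree needed for group schemes of order at most $N$ lies between $\exp(N^a)$ and $\exp(N^b)$ for two positive constants $a,b$ and all large $N$. For finite groups it is less than $N$. The upper bound is the case $A=\kk$ of the following effective version of the theorem recalled above, for finite $G$.

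\begin{theorem}\label{thm-upper}
Let $G$ be a finite group scheme of order $N\ge2$. Let $p^n$ be the largest power of $p$ dividing $N$, and let $d$ be the Krull dimension of $H^*(G,\kk)$; one has $d\le n$. Let $V$ be a $G$-module of dimension $v$, let $A$ be the quotient of $S(V)$ by a proper homogeneous $G$-stable ideal, and let $\rho$ be the regularity of the $S(V)$-module $A$. Place $H^i(G,A_j)$ in degree $i+2j$ and put
$$D=\big(N(\rho+1)\big)^{2(n+v+3)^2\,2^{d+v}}\;.$$
Then the graded commutative algebra $H^*(G,A)$ has regularity at most $D$, and it has a presentation with generators of degree at most $D$ and relations of degree at most $2D$.
\end{theorem}

Ungraded algebras $A$ are dealt with in remark \ref{rk-ungraded}. The lower bound comes from the examples below. As usual, $\alpha_p$ denotes the Frobenius kernel of $\Ga$.

\begin{theorem}\label{thm-lower}
There is an absolute constant $C$ such that, over any field $\kk$ of characteristic $p>0$ and for any $q\ge1$, one can find:
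\begin{enumerate}
\item a representation $V$ of $Q=(\alpha_p)^a$, with $a\le Cq$ and $\dim V\le Cq$, such that $S(V)^Q$ is not generated in degrees at most $2^{2^q}$;
\item a unipotent infinitesimal group scheme $G$, of height at most two and of order at most $p^{Cq}$, such that $\beta(G)>2^{2^q}$;
\item a restricted Lie algebra of dimension at most $Cp^2q$ whose restricted cohomology ring is not generated in degrees at most $2^{2^q}$.
\end{enumerate}
\end{theorem}

By (1), no polynomial in the order of $G$ and the dimension of $V$ bounds the degrees of the generating invariants of a finite group scheme.

In the proof of theorem \ref{thm-upper}, the universal classes provide a system of parameters of small degree. The associated Koszul complex is controlled by the method of Benson and Carlson \cite{BC}. To get back from the Koszul complex to the cohomology ring, we adapt to differential graded modules the induction by generic hyperplane sections which Bayer and Mumford \cite{BM} and Caviglia and Sbarra \cite{CS} used for polynomial ideals.

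The source of the double exponential in theorem \ref{thm-lower} is the family of ideals of Mayr and Meyer \cite{MM}, in the form given by Bayer and Stillman \cite{BS}. Our task is to carry their syzygies into the cohomology of a group scheme of small order. We use vector group actions of the kind introduced by Nagata \cite{Nagata}, together with a grading which has no counterpart for finite groups. The idea of storing a module with bad syzygies in the first graded piece of an algebra is familiar in commutative algebra, see \cite{Ullery}.

\section{Group schemes and graded modules}\label{sec-recall}

This section collects the facts used later. The statement of theorem \ref{thm-upper} is insensitive to field extensions, so we assume in sections \ref{sec-recall} and \ref{sec-upper} that $\kk$ is algebraically closed.

\subsection{Finite group schemes}
A finite group scheme $G$ is a semidirect product $G^0\rtimes\pi$ of an infinitesimal group scheme by a finite group. The algebra $\kk[G^0]$ is of the form $\kk[x_1,\dots,x_s]/(x_1^{p^{r_1}},\dots,x_s^{p^{r_s}})$, and the largest of the $r_i$ is the \emph{height} $r$ of $G^0$. In particular $p^r$ divides $|G^0|$. Projective and injective $G$-modules coincide, and the tensor product of a projective module with any module is projective.

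By a \emph{point} of $G$ we mean an algebra morphism $H^{\mathrm{even}}(G,\kk)\to\kk$. A point is \emph{trivial} if it vanishes in positive degrees. We use the following results.

\begin{enumerate}
\item[(G1)] \cite[Thms 1.1 and 1.5]{FS} The algebra $H^*(G,\kk)$ is finitely generated, and $H^*(G,M)$ is a finite module over it if $M$ is finite dimensional. If $G$ is infinitesimal of height $r$, then $H^*(G,\kk)$ is finite over a subalgebra generated by classes of degrees $2,2p,\dots,2p^{r-1}$. These are the classes provided by the universal classes.
\item[(G2)] \cite{Evens1} Let $\pi$ be a finite group, $S$ a finitely generated commutative $\kk$-algebra and $M$ a finitely generated $S\pi$-module. Then $H^*(\pi,M)$ is a finite $H^*(\pi,\kk)\otimes S$-module.
\item[(G3)] \cite{Quillen} Every point of a finite group comes from a point of an elementary abelian $p$-subgroup.
\end{enumerate}

By (G1) and the Nullstellensatz, $H^*(G,\kk)$ is finite over the subalgebra generated by a family of classes of positive even degrees if and only if these classes have no nontrivial common zero.

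\begin{lemma}\label{lm-size}
Let $p^n$ be the largest power of $p$ dividing the order of $G$, and let $M$ be a finite dimensional $G$-module. The Poincar\'e series of $H^*(G,M)$ is bounded coefficientwise by $(\dim M)(1-t)^{-n}$. In particular, the Krull dimension of $H^*(G,\kk)$ is at most $n$.
\end{lemma}
\begin{proof}
Restriction to the preimage of a Sylow $p$-subgroup of $\pi$ is injective, so we may assume that $\pi$ is a $p$-group. If $\pi\ne1$, then $G$ has a normal subgroup scheme with quotient $\mathbb{Z}/p$. Since $\dim H^i(\mathbb{Z}/p,M')\le\dim M'$ for all $i$ and $M'$, the Lyndon--Hochschild--Serre spectral sequence reduces us by induction to the case $G=G^0$.

In this case, filter the Hochschild complex by the powers of the augmentation ideal of $\kk[G]$, as in \cite[I.9.13]{Jantzen}. The graded complex is the Hochschild complex of the product of the Frobenius kernels $(\Ga)_{r_i}$, acting trivially on $M$. The group algebra of this product is $\kk[X_1,\dots,X_n]/(X_1^p,\dots,X_n^p)$, and its cohomology has Poincar\'e series $(1-t)^{-n}$.
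\end{proof}

\subsection{Regularity}\label{subsec-reg}
If $M$ is a graded vector space, $\tp M$ is the supremum of the degrees in which $M$ is nonzero. Let $H$ be a finitely generated connected graded commutative algebra, with maximal homogeneous ideal $\mm$. Following \cite{Benson,Sym1}, its regularity is defined in terms of local cohomology:
$$\Reg H=\max_i\big(\tp H^i_\mm(H)+i\big)\;.$$

Now let $R=\kk[y_1,\dots,y_m]$ be a polynomial algebra whose variables all have the same even degree $e\ge2$, and let $\mm=(y_1,\dots,y_m)$. For a finite graded $R$-module $M$, we use the normalization
$$\reg M=\max_i\big(\tp H^i_\mm(M)+ie\big)\;.$$
After splitting $M$ according to the degree modulo $e$ and rescaling, this is the usual regularity of modules over a standard graded ring. So we have the following standard properties, see \cite[Section 20.5]{Eisenbud}.

\begin{enumerate}
\item[(R1)] $M$ has a presentation with generators of degree at most $\reg M$ and relations of degree at most $\reg M+e$.
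\item[(R2)] If $M'\subset M$ has finite codimension, then $\reg M'$ is at most the maximum of $\reg M$ and $\tp(M/M')+e$.
\item[(R3)] Every $y\in R$ of degree $e$ outside a finite union of proper subspaces has a finite dimensional kernel on $M$. Such a $y$ acts injectively on $M/H^0_\mm(M)$, and $\reg M$ is at most the maximum of $\reg(M/yM)$ and $\tp H^0_\mm(M)$.
\item[(R4)] If $H$ is an algebra as above which is finite over $R$, then $$\Reg H\le\reg H\le \Reg H+m(e-1)\;.$$
\end{enumerate}

Let $X$ be a differential graded (dg) $R$-module, with a differential of degree $+1$. If $y\in R$ has degree $e$, we write $X\kos y$ for the cone of $y:X[-e]\to X$. By iteration we get the Koszul complex $X\kos(y_1,\dots,y_i)$. If the $y_j$ are linearly independent, it only depends on their span up to isomorphism. Its cohomology is annihilated by $y_1,\dots,y_i$.

\section{The upper bound}\label{sec-upper}

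We keep the notation of theorem \ref{thm-upper}, and we put
$$e=2N\prod_{b=1}^n(p^b-1)\;,\qquad m=d+v\;.$$
Observe that $2n\le e\le N^{n+2}$. The proof has three steps.

{\bf Step 1 (section \ref{subsec-param}).} We construct $m$ parameters for $H^*(G,A)$, all of degree $e$.

{\bf Step 2 (section \ref{subsec-koszul}).} We let them act on a complex computing $H^*(G,A)$, and we bound the cohomology of the resulting Koszul complex.

{\bf Step 3 (section \ref{subsec-lift}).} We bound the regularity of the cohomology of any dg module in terms of its Koszul complex. The double exponential appears at this step.

\subsection{Step 1: parameters}\label{subsec-param}

\begin{proposition}[Step 1]\label{prop-param}
There are classes $\zeta_1,\dots,\zeta_d\in H^e(G,\kk)$ such that $H^*(G,\kk)$ is finite over $\kk[\zeta_1,\dots,\zeta_d]$. There is a regular sequence $\theta_1,\dots,\theta_v$ in $S(V)$ consisting of $G$-invariant elements of $S^{e/2}(V)$.
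\end{proposition}
\begin{proof}
We first treat the finite group $\pi$. Let $c_i\in H^{2i}(\pi,\kk)$ be the Chern classes of its complex regular representation, and let $x$ be a nontrivial point of $\pi$. By (G3), $x$ comes from a nontrivial point of an elementary abelian subgroup $E$. The values at this point of the first Chern classes of the characters of $E$ form an additive subgroup $\Lambda\subset\kk$, of order $p^j$ with $1\le j\le n$. We have
$$\sum_i c_i(x)\,T^i=\prod_{u\in\Lambda}(1+uT)^{|\pi|/p^j}\;.$$
The polynomial $\prod_{u\in \Lambda}(T+u)$ is additive. So the lowest nonconstant term of $\prod_{u\in \Lambda}(1+uT)$ has degree $p^j-p^l$ for some $0\le l<j$. If $p^h$ is the $p$-part of $|\pi|/p^j$, it follows that $c_i(x)\ne0$ for $i=p^{h+l}(p^{j-l}-1)$, and $2i$ divides $e$. Hence $H^*(\pi,\kk)$ is finite over the subalgebra $S'$ generated by $H^e(\pi,\kk)$.

Next we treat $G^0$. By (G1), the classes of degree $2|G^0|$ have no nontrivial common zero. Let $\zeta$ be such a class, represented by a cocycle on a projective resolution of $\kk$. The tensor product of the $\pi$-conjugates of this resolution is a resolution of $\kk$ by $G$-modules. As $\zeta$ has even degree, the tensor product of the conjugates of the cocycle is $G$-equivariant. It defines a class in $H^{2N}(G,\kk)$ whose restriction to $G^0$ is $\prod_{g\in\pi}g\zeta$; this is the norm of Evens \cite{Evens2}. Since $\kk$ is infinite, we can choose $\zeta$ nonzero at all the $\pi$-conjugates of a given nontrivial point of $G^0$. So $H^*(G^0,\kk)$ is finite over the subalgebra $S\subset H^*(G,\kk)$ generated by $H^{2N}(G,\kk)$.

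The Lyndon--Hochschild--Serre spectral sequence
$$H^*(\pi,H^*(G^0,\kk))\Longrightarrow H^*(G,\kk)$$
is a spectral sequence of $S'\otimes S$-modules, and its second page is a finite module by (G2). Hence so is $H^*(G,\kk)$. As $2N$ divides $e$, this algebra is finite over the subalgebra generated by $H^e(G,\kk)$. Noether normalization gives the classes $\zeta_i$.

Finally, let $u\in V$. The element $u^{|G^0|}\in S(V)$ is $G^0$-invariant, so the product of its $\pi$-conjugates is a $G$-invariant of degree $N$. When $u$ varies, these products have no common zero other than the origin. So $S(V)$ is finite over the subalgebra generated by $S^{e/2}(V)^G$. Noether normalization gives a system of parameters $\theta_1,\dots,\theta_v$ in this space, and it is a regular sequence because $S(V)$ is Cohen--Macaulay.
\end{proof}

\subsection{Step 2: the Koszul complex}\label{subsec-koszul}
Let $P$ be a resolution of $\kk$ by finite dimensional projective $G$-modules, and represent each $\zeta_i$ by a chain map $P\to P[e]$. The complex $\mathcal{P}=P^{\otimes(d+1)}$ is again a projective resolution of $\kk$. Let $\zeta_i$ act on its $i$-th factor. Since $e$ is even, these actions commute strictly. Thus, for every $G$-module $B$, the complex $X(B)=\Hom_G(\mathcal{P},B)$ is a dg module over $\kk[\zeta_1,\dots,\zeta_d]$, whose cohomology is $H^*(G,B)$ with the action given by cup products.

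The next lemma is in the spirit of \cite{BC}. We abbreviate $(\zeta_1,\dots,\zeta_d)$ to $\zeta$ and $(\theta_1,\dots,\theta_v)$ to $\theta$.

\begin{lemma}\label{lm-BC}
If $B$ is finite dimensional, the cohomology of $X(B)\kos\zeta$ vanishes in degrees greater than $d(e-1)$, and its total dimension is at most $e^{2n}\dim B$.
\end{lemma}
\begin{proof}
We have $X(B)\kos\zeta=\Hom_G(\mathcal{P}',B)$, where $\mathcal{P}'$ is obtained from $\mathcal{P}$ by replacing its $i$-th factor by the fibre of $\zeta_i:P\to P[e]$, for $1\le i\le d$. Each fibre has homology $\kk$ in homological degrees $0$ and $e-1$ only. So $\mathcal{P}'$ is a nonnegatively graded chain complex of projectives with no homology above degree $d(e-1)$. Let $\mathcal{P}''$ be the minimal complex of projectives homotopy equivalent to $\mathcal{P}'$.

By (G1) and proposition \ref{prop-param}, the cohomology of $X(B)\kos\zeta$ is a finite $\kk[\zeta]$-module. It is annihilated by the $\zeta_i$, so it is finite dimensional. Taking for $B$ the finitely many simple modules, we see that $\mathcal{P}''$ is bounded. If its top term were in a degree greater than $d(e-1)$, the differential would be injective on this term. It would then be split injective, because projective modules are injective, and this contradicts minimality. The vanishing statement follows.

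By the long exact sequences of the cones, the cohomology of $X(B)\kos\zeta$ in degree $s$ has dimension at most $\sum_a\binom{d}{a}\dim H^{s-a(e-1)}(G,B)$. We sum over $s\le d(e-1)$ and apply lemma \ref{lm-size}. Using $d\le n$ and $2n\le e$, we get the bound
$$2^d\binom{d(e-1)+n}{n}\dim B\;\le\;2^d\big(d(e-1)+1\big)^n\dim B\;\le\;e^{2n}\dim B\;.\qedhere$$
\end{proof}

Now put $X=\bigoplus_jX(A_j)[-2j]$. Its cohomology is $H^*(G,A)$, graded as in theorem \ref{thm-upper}. Multiplication by $\theta_i$ has degree $e$ on $X$ and commutes with the $\zeta_j$. So $X$ is a dg module over the polynomial algebra $R=\kk[\zeta,\theta]$, which has $m$ variables of degree $e$.

\begin{proposition}[Step 2]\label{prop-koszul}
The cohomology of $X\kos(\theta,\zeta)$ vanishes in degrees greater than $2\rho+m(e-1)$, and its total dimension is at most $e^{2n}\big(e(\rho+1)\big)^v$.
\end{proposition}
\begin{proof}
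The Koszul complex of $\theta$ on $A$ is a complex of graded $G$-modules. Since $\theta$ is a regular sequence in $S(V)$, its homology is
$$B_a=\Tor_a^{S(V)}\big(A,\,S(V)/(\theta)\big)\;,\qquad 0\le a\le v\;.$$
We estimate $B_a$ with the minimal free resolution of $A$. The $a$-th term of this resolution is generated in degrees at most $\rho+a$, by a subquotient of $\Lambda^a(V)\otimes A_{\le\rho}$. Hence the ranks of the terms add up to at most $2^v(\rho+1)^v$. The algebra $S(V)/(\theta)$ has dimension $(e/2)^v$ and top degree $v(e/2-1)$. Therefore
$$\sum_a\dim B_a\le\big(e(\rho+1)\big)^v\;,$$
and $B_{a,j}\ne0$ implies $j\le\rho+a+v(e/2-1)$, whence $2j-a\le2\rho+v(e-1)$.

The canonical truncations of the Koszul complex of $\theta$ on $A$ induce a finite filtration of $X\kos(\theta,\zeta)$. Its graded pieces are quasi-isomorphic to the direct sums over $j$ of the complexes $(X(B_{a,j})\kos\zeta)[a-2j]$. We conclude by lemma \ref{lm-BC}.
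\end{proof}

\subsection{Step 3: from the Koszul complex to regularity}\label{subsec-lift}
The following statement does not involve group schemes.

\begin{proposition}[Step 3]\label{prop-lift}
Let $R=\kk[y_1,\dots,y_m]$ be as in section \ref{subsec-reg}, and let $X$ be a dg $R$-module with no cohomology in negative degrees. Assume that the cohomology of $X\kos(y_1,\dots,y_m)$ has total dimension at most $\lambda$ and vanishes in degrees greater than $\mu\ge0$. Then $H^*(X)$ is a finite $R$-module, and
$$\reg H^*(X)\le e\,\big(1+\mu/e+\lambda\big)^{2^m}\;.$$
\end{proposition}
\begin{proof}
Let $H_i$ be the cohomology of $X\kos(y_1,\dots,y_i)$. It is zero in negative degrees. Let $K_i$ be the kernel of $y_i$ on $H_{i-1}$, and let $K_i'$ be the module $K_i$ with degrees raised by $e-1$. There are exact sequences of graded $R$-modules
$$0\to H_{i-1}/y_iH_{i-1}\to H_i\to K'_i\to0\;.\qquad(*)$$
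By descending induction on $i$ and the graded Nakayama lemma, $H_0$ is a finite module. Then $(*)$ shows that all the $H_i$ are finite, for any basis $y_1,\dots,y_m$ of the degree $e$ part of $R$. Changing this basis does not change $H_m$. So by (R3) we may choose $y_1,\dots,y_m$ one after the other in such a way that every $K_i$ is finite dimensional. We put
$$\rho_i=\max(0,\reg H_i)\;,\qquad\lambda_i=\dim H^0_\mm(H_i)\;,\qquad\omega_i=1+\rho_i/e+\lambda_i\;.$$
As $H_m$ is finite dimensional, $\omega_m\le1+\mu/e+\lambda$. It suffices to prove that $\omega_{i-1}\le\omega_i^2$ for $1\le i\le m$.

Let $T=H^0_\mm(H_{i-1})$, so that $K_i\subset T$. Since $y_i$ is injective on $H_{i-1}/T$, the module $T/y_iT$ embeds in $H_{i-1}/y_iH_{i-1}$, hence in $H^0_\mm(H_i)$. As $T$ is finite dimensional, we obtain
$$\dim K_i=\dim T/y_iT\le\lambda_i\;.$$
On the other hand, $K'_i$ is a quotient of $H_i$, so it is generated in degrees at most $\rho_i$ by (R1). If it is nonzero in a degree $s>\rho_i$, it is therefore nonzero in degree $s-e$. Comparing with its dimension, we get $\tp K'_i\le\rho_i+(\lambda_i-1)e$. The top degree of $T$ is annihilated by $y_i$, so
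$$\tp T\le\tp K'_i\le\rho_i+(\lambda_i-1)e\;.$$
Now (R2) applied to $(*)$, followed by (R3), gives $\rho_{i-1}\le\rho_i+\lambda_ie$. Moreover, the $\kk[y_i]$-module $T$ is generated by at most $\lambda_i$ homogeneous elements of nonnegative degrees. The bound on $\tp T$ then gives $\lambda_{i-1}\le\lambda_i(\rho_i/e+\lambda_i)\le\lambda_i\omega_i$. Altogether,
$$\omega_{i-1}\le\omega_i+\lambda_i\omega_i\le\omega_i^2\;.\qedhere$$
\end{proof}

\begin{proof}[Proof of theorem \ref{thm-upper}]
The inequality $d\le n$ is in lemma \ref{lm-size}. Put $E=e(\rho+1)$. By proposition \ref{prop-koszul}, we may apply proposition \ref{prop-lift} with $\lambda=E^{2n+v}$ and $\mu=2\rho+m(e-1)$. We have
$$1+\mu/e\le(1+m)(1+\rho)\le E^{n+v}\;.$$
(If $n+v=0$, then $m=\rho=0$.) So $1+\mu/e+\lambda\le E^{2n+v+1}$. Since $E\le(N(\rho+1))^{n+2}$, we obtain
$$\reg H^*(G,A)\le E^{(2n+v+2)2^m}\le D\;,$$
and also $e\le D$. By (R4), $\Reg H^*(G,A)\le D$.

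By (R1), the $R$-module $H^*(G,A)$ has generators $h_0=1,h_1,\dots$ of degree at most $D$, with relations of degree at most $D+e$. The variables of $R$ and the $h_i$ generate the algebra. A full set of relations consists of the equation $h_0=1$, the module relations, and an expression of each product $h_ih_j$ as an $R$-linear combination of the generators. All of them have degree at most $2D$.
\end{proof}

\begin{remark}\label{rk-ungraded}
If the ideal of $A$ is generated in degrees at most $\delta$, then $\rho+1\le(2\delta)^{2^v}$ by \cite{CS}. So $D$ is bounded explicitly in terms of $N$, $v$ and $\delta$.

An arbitrary finitely generated $G$-algebra $A\ne 0$ is generated by a finite dimensional submodule $V$. Let $A_{\le j}$ be the span of the products of at most $j$ elements of $V$. Theorem \ref{thm-upper} applies to the Rees algebra $\bigoplus_jA_{\le j}$, which is a graded quotient of $S(V\oplus\kk)$. Since $H^*(G,A)$ is the colimit of the $H^*(G,A_{\le j})$, it is a quotient of the cohomology of the Rees algebra. So the bound on generators carries over to $H^*(G,A)$.
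\end{remark}

\section{Generators of large degree}\label{sec-lower}

We now prove theorem \ref{thm-lower}. All the constructions take place over $\mathbb{F}_p$, and are then extended to $\kk$.

\subsection{A matrix of linear forms}
Our starting point is the following result. It comes from the word problem for commutative monoids, and it holds over any field.

\begin{theoremnn}[{\cite{MM,BS}, see also \cite[Section 3]{BM}}]
There is an absolute constant $C_0$ with the following property. For every $q\ge1$ there are at most $C_0q$ nonconstant homogeneous polynomials $f_j$ in at most $C_0q$ variables, each one a monomial or a difference of two monomials of degree at most $C_0$, whose module of syzygies
$$\Big\{(g_j)\;:\;\sum f_jg_j=0\Big\}\;,$$
graded by the degree of $f_jg_j$, is not generated in degrees less than $2^{2^q}$.
\end{theoremnn}

\begin{lemma}\label{lm-matrix}
There is an absolute constant $C_1$ with the following property. For every $q\ge1$ there is an $a\times b$ matrix $L=(\ell_{ij})$ of linear forms in $\nu\ge2$ variables, with coefficients in $\mathbb{F}_p$ and with $a,b,\nu\le C_1q$, such that:
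\begin{enumerate}
\item each column of $L$ involves at most two variables;
\item the kernel of $L$, graded by the degree of the entries of a vector, is not generated in degrees less than $2^{2^q}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the polynomials $f_j$ above and add a new variable $z$. We write a system of linear equations over the enlarged polynomial ring, and $L$ will be its matrix. There is one unknown $g_j$ for each $f_j$. For each term $\pm x_{i_1}\cdots x_{i_\delta}$ of $f_j$, we add new unknowns $h_1,\dots,h_\delta$ and the equations
$$z\,h_1=x_{i_1}g_j\;,\qquad z\,h_t=x_{i_t}h_{t-1}\quad(2\le t\le\delta)\;.$$
We add one last equation $\sum\pm z\,h_\delta=0$, where the sum runs over all the terms of all the $f_j$, taken with their signs. The size estimates and property (1) are clear.

The equations attached to a term of $f_j$ imply $z^\delta h_\delta=x_{i_1}\cdots x_{i_\delta}g_j$, where $\delta=\deg f_j$. So their solutions are given by $g_j=z^\delta g'_j$ and $h_t=z^{\delta-t}x_{i_1}\cdots x_{i_t}g'_j$, with $g'_j$ arbitrary. The last equation becomes $\sum f_jg'_j=0$. Hence $\ker L$ is isomorphic, as a graded module, to the tensor product of $\kk[z]$ with the module of syzygies of the $f_j$. This proves (2).
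\end{proof}

We fix $q$ and such a matrix $L$ for the rest of the section.

\subsection{Invariants}\label{subsec-inv}
Let $W$ be the space of linear forms in the $\nu$ variables, let $U$ be a vector space with basis $u_1,\dots,u_b$, and let $V=W\oplus U$. The vector group $\Ga^a$ acts on $V$, trivially on $W$ and by
$$(t_1,\dots,t_a)\cdot u_j=u_j+\sum_it_i\,\ell_{ij}\;.$$
Let $Q=(\alpha_p)^a$ be its Frobenius kernel.

\begin{proof}[Proof of theorem \ref{thm-lower}(1)]
As $Q$ has height one, $S(V)^Q$ is the common kernel of the derivations $\partial_i=\sum_j\ell_{ij}\,\partial/\partial u_j$. They are homogeneous for the degree in $U$, so $S(V)^Q$ is graded by this degree as well. Its part of $U$-degree zero is $S(W)$. Its part of $U$-degree one consists of the elements $\sum g_ju_j$ with $(g_j)\in\ker L$. A minimal generator of degree $t$ of the $S(W)$-module $\ker L$ therefore yields an indecomposable element of degree $t+1$ of $S(V)^Q$. We conclude by lemma \ref{lm-matrix}.
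\end{proof}

\subsection{From invariants to cohomology}
For a finite dimensional vector space $M$, let $K(M)$ be the Frobenius kernel of the vector group $\mathrm{Spec}\,S(M)$. It has order $p^{\dim M}$. By \cite[I.4.27]{Jantzen}, there are $GL(M)$-equivariant isomorphisms of algebras
$$H^*(K(M),\kk)\simeq\begin{cases}\Lambda(M)\otimes S(M^{(1)})&\text{if $p$ is odd,}\\ S(M)&\text{if $p=2$,}\end{cases}$$
where $M$ is in degree $1$ and its Frobenius twist $M^{(1)}$ is in degree $2$.

Let $\Gamma$ be a finite group scheme acting linearly on $M$. The homotheties of $M$ define an action of $\Gm$ on $\Gamma\ltimes K(M)$ which is trivial on $\Gamma$. Hence the spectral sequence
$$E_2^{s,t}=H^s\big(\Gamma,H^t(K(M),\kk)\big)\Longrightarrow H^{s+t}(\Gamma\ltimes K(M),\kk)\qquad(**)$$
and its abutment carry an additional grading, which we call the \emph{weight}. It is preserved by the differentials and additive on products. The space $M$ has weight $1$, and $M^{(1)}$ has weight $p$.

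\begin{proposition}\label{prop-quotient}
The graded algebra $H^*(\Gamma\ltimes K(M),\kk)$ surjects onto $S(M^{(1)})^\Gamma$ if $p$ is odd, and onto $S(M)^\Gamma$ if $p=2$.
\end{proposition}
\begin{proof}
Assume that $p$ is odd. The weights occurring in row $t$ of $(**)$ are at most $pt/2$. An element of $S^j(M^{(1)})^\Gamma\subset E_2^{0,2j}$ has weight $pj$, and its differentials land in rows $t<2j$, where this weight does not occur. So it is the restriction of a class of $\Gamma\ltimes K(M)$. The required surjection is the restriction to $K(M)$, followed by the equivariant algebra morphism $\Lambda(M)\otimes S(M^{(1)})\to S(M^{(1)})$ which kills $M$.

If $p=2$, row $t$ has weight $t$. So $(**)$ has no nonzero differential, and the restriction to $K(M)$ maps onto $S(M)^\Gamma$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm-lower}(2)]
Let $V$ and $Q$ be as in section \ref{subsec-inv}. If $p=2$, we take $\Gamma=Q$. If $p$ is odd, we take for $\Gamma$ the second Frobenius kernel of $\Ga^a$. It acts on $V^{(1)}$ through the Frobenius morphism, which maps $\Gamma$ onto $Q$. As $V$ is defined over $\mathbb{F}_p$, the algebra $S(V^{(1)})^\Gamma$ is then isomorphic to $S(V)^Q$, with degrees doubled.

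In both cases $G=\Gamma\ltimes K(V)$ is unipotent of height at most two, and its order is at most $p^{2a+b+\nu}$. By proposition \ref{prop-quotient} and part (1), its cohomology ring has a graded quotient which is not generated in degrees at most $2^{2^q}$.
\end{proof}

\subsection{Restricted Lie algebras}
Restricted Lie algebras of dimension $s$ correspond to infinitesimal group schemes of height at most one and order $p^s$, with the same cohomology. Such group schemes act trivially on Frobenius twists, so for odd $p$ we need another construction. We realize $\ker L$ in the cohomology of a module, which is reminiscent of the realization theorem of Benson and Pevtsova \cite{BP}. Here the dimension of the module must be linear in $q$, and this is where the sparseness of $L$ is used.

Let $\Gamma_0=\alpha_p\rtimes\mu_p$ be the Frobenius kernel of the group of affine transformations of the line. Taking $\mu_p$-invariants in $H^*(\alpha_p,\kk)$, we find that $H^*(\Gamma_0,\kk)$ is a polynomial algebra on one class of degree $2$. Put $\Gamma=(\Gamma_0)^\nu$, and identify $H^*(\Gamma,\kk)$ with $S(W)$, in such a way that the $i$-th variable comes from the $i$-th factor.

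\begin{lemma}\label{lm-module}
There is a $\Gamma$-module $M$ of dimension at most $a+bp^2$ such that $\bigoplus_tH^{2t+1}(\Gamma,M)$ is isomorphic to $\ker L$ as an $S(W)$-module, with $H^{2t+1}(\Gamma,M)$ corresponding to the degree $t$.
\end{lemma}
\begin{proof}
The projective cover of $\kk$ over $\Gamma_0$ is uniserial of dimension $p$, and its composition factors are the $p$ characters of $\mu_p$. In particular its socle is nontrivial as a representation. Since this module is also injective, its cohomology vanishes in all degrees.

For each column $j$, choose two variables which include those occurring in this column. Let $\Gamma_j\simeq(\Gamma_0)^2$ be the corresponding quotient of $\Gamma$, and let
$$0\to\Omega_j\to P_j\to\kk\to0$$
be the projective cover of $\kk$ over $\Gamma_j$, which has dimension $p^2$. We view it as a sequence of $\Gamma$-modules. The K\"unneth formula gives $H^*(\Gamma,P_j)=0$. So the connecting map is an isomorphism of $S(W)$-modules
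$$H^{*}(\Gamma,\kk)\xrightarrow{\ \simeq\ }H^{*+1}(\Gamma,\Omega_j)\;.$$
Each entry $\ell_{ij}$ of column $j$ belongs to $H^2(\Gamma_j,\kk)\simeq\Ext^1_{\Gamma_j}(\Omega_j,\kk)$. By inflation, these classes define an extension of $\Gamma$-modules
$$0\to\kk^a\to M\to\bigoplus_{j=1}^b\Omega_j\to0\;.$$
Its connecting map in cohomology is, up to sign, the map $L:S(W)^b\to S(W)^a$. The cohomology of $\kk^a$ lies in even degrees, and that of the $\Omega_j$ lies in odd degrees. So the long exact sequence identifies the odd cohomology of $M$ with $\ker L$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm-lower}(3)]
Let $G=\Gamma\ltimes K(M)$, with $M$ as in lemma \ref{lm-module}. It has height one, and its Lie algebra has dimension at most $2\nu+a+bp^2$. In $(**)$, all the weights are nonnegative, the weight $0$ part is row $0$, and the weight $1$ part is row $1$. So the weight $0$ part of $H^*(G,\kk)$ is $S(W)$, and its weight $1$ part is the $S(W)$-module $H^{*-1}(\Gamma,M)$. A minimal generator of degree $t$ of $\ker L$ thus yields an indecomposable element of degree $2t+2$ of $H^*(G,\kk)$. We conclude by lemma \ref{lm-matrix}.
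\end{proof}

\section{Proof of theorem \ref{thm-main}}

Let $G$ be a nontrivial finite group scheme of order at most $p^n$. Theorem \ref{thm-upper} with $A=\kk$, that is with $v=\rho=0$, shows that $\beta(G)$ and $\Reg(G)$ are at most $(p^n)^{2(n+3)^22^n}$. These are the upper bounds.

For the lower bounds, let $q$ be the integer part of $n/C$, where $C$ is the constant of theorem \ref{thm-lower}. If $q\ge 1$, part (2) of this theorem provides a group scheme $G$ of order at most $p^n$ with $\beta(G)>2^{2^q}$. We extend the scalars to an algebraic closure, which changes neither $\beta(G)$ nor $\Reg(G)$. By proposition \ref{prop-param}, $H^*(G,\kk)$ is finite over a polynomial algebra on $d\le n$ classes of degree $e\le p^{n(n+2)}$. Properties (R1) and (R4) then give
$$\beta(G)\le\max\big(e,\ \Reg(G)+d(e-1)\big)\;.$$
For $n$ large enough with respect to $p$, we have $2^{2^q}>e$, and it follows that
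$$\Reg(G)\ge2^{2^q}-n\,p^{n(n+2)}\;.$$
So both lower bounds hold for large $n$ with $c=1/(2C)$. This completes the proof of theorem \ref{thm-main}.

The same argument, applied to theorem \ref{thm-lower}(3), shows that for each $p$ the regularity of the cohomology of a restricted Lie algebra can be doubly exponential in its dimension.

\begin{remark}
One may compare section \ref{subsec-inv} with the action of the finite group $\mathbb{F}_p^a\subset\Ga^a$ on the same module $V$. The elements $\sum g_ju_j$ with $(g_j)\in\ker L$ are still invariant. But $\mathbb{F}_p^a$ is not stable under the homotheties of $\Ga^a$, so its ring of invariants is only filtered by the degree in $U$. By \cite{Sym2}, these elements are polynomials in invariants of small degree, in which the terms of higher $U$-degree cancel. For $(\alpha_p)^a$, the grading forbids such cancellations.

Several questions remain. Theorem \ref{thm-main} places the ratio $(\log_2\log_2\beta_n)/n$ asymptotically between $c$ and $1$, and we do not know whether it converges. Our examples are solvable, and we do not know whether the Frobenius kernels of reductive groups always have regularity zero. Finally, theorem \ref{thm-upper} only covers finite group schemes. We have not obtained an explicit bound for the generators of $H^*(G,A)$ when $G$ is reductive of positive dimension.
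\end{remark}

\begin{thebibliography}{99}

\bibitem{BM} D.~Bayer, D.~Mumford, \emph{What can be computed in algebraic geometry?}, in: Computational algebraic geometry and commutative algebra (Cortona, 1991), Cambridge Univ. Press, 1993, 1--48.

\bibitem{BS} D.~Bayer, M.~Stillman, \emph{On the complexity of computing syzygies}, J. Symbolic Comput. 6 (1988), 135--147.

\bibitem{Benson} D.~J.~Benson, \emph{Dickson invariants, regularity and computation in group cohomology}, Illinois J. Math. 48 (2004), 171--197.

\bibitem{BC} D.~J.~Benson, J.~F.~Carlson, \emph{Projective resolutions and Poincar\'e duality complexes}, Trans. Amer. Math. Soc. 342 (1994), 447--488.

\bibitem{BP} D.~J.~Benson, J.~Pevtsova, \emph{A realization theorem for modules of constant Jordan type and vector bundles}, Trans. Amer. Math. Soc. 364 (2012), 6459--6478.

\bibitem{CS} G.~Caviglia, E.~Sbarra, \emph{Characteristic-free bounds for the Castelnuovo--Mumford regularity}, Compos. Math. 141 (2005), 1365--1373.

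\bibitem{Eisenbud} D.~Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Graduate Texts in Math. 150, Springer, 1995.

\bibitem{Evens1} L.~Evens, \emph{The cohomology ring of a finite group}, Trans. Amer. Math. Soc. 101 (1961), 224--239.

\bibitem{Evens2} L.~Evens, \emph{A generalization of the transfer map in the cohomology of groups}, Trans. Amer. Math. Soc. 108 (1963), 54--65.

\bibitem{FS} E.~M.~Friedlander, A.~Suslin, \emph{Cohomology of finite group schemes over a field}, Invent. Math. 127 (1997), 209--270.

\bibitem{Jantzen} J.~C.~Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem{Lau} E.~Lau, \emph{Perfect complexes on finite flat affine groupoids}, arXiv:2602.19269.

\bibitem{MM} E.~W.~Mayr, A.~R.~Meyer, \emph{The complexity of the word problems for commutative semigroups and polynomial ideals}, Adv. Math. 46 (1982), 305--329.

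\bibitem{Nagata} M.~Nagata, \emph{On the 14-th problem of Hilbert}, Amer. J. Math. 81 (1959), 766--772.

\bibitem{Quillen} D.~Quillen, \emph{The spectrum of an equivariant cohomology ring I, II}, Ann. of Math. 94 (1971), 549--602.

\bibitem{Sym1} P.~Symonds, \emph{On the Castelnuovo--Mumford regularity of the cohomology ring of a group}, J. Amer. Math. Soc. 23 (2010), 1159--1173.

\bibitem{Sym2} P.~Symonds, \emph{On the Castelnuovo--Mumford regularity of rings of polynomial invariants}, Ann. of Math. 174 (2011), 499--517.

\bibitem{TouzeUniv} A.~Touz\'e, \emph{Universal classes for algebraic groups}, Duke Math. J. 151 (2010), 219--249.

\bibitem{TouzeTwist} A.~Touz\'e, \emph{A construction of the universal classes for algebraic groups with the twisting spectral sequence}, Transform. Groups 18 (2013), 539--556; arXiv:1106.6183.

\bibitem{TVdK} A.~Touz\'e, W.~van der Kallen, \emph{Bifunctor cohomology and cohomological finite generation for reductive groups}, Duke Math. J. 151 (2010), 251--278.

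\bibitem{Ullery} B.~Ullery, \emph{Designer ideals with high regularity}, Math. Res. Lett. 21 (2014), 1215--1225.

\bibitem{VdK} W.~van der Kallen, \emph{Cohomology with Grosshans graded coefficients}, in: Invariant theory in all characteristics, CRM Proc. Lecture Notes 35, Amer. Math. Soc., 2004, 127--138.

\bibitem{VdKBase} W.~van der Kallen, \emph{A Friedlander--Suslin theorem over a noetherian base ring}, Transform. Groups, published online 2023.

\end{thebibliography}

\end{document}
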